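\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\CC}{\overline{\mathbb C}}
\newcommand{\VV}{\mathcal V}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\title{Signed Green functions and contours of minimal capacity for arbitrary analytic germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Pad\'e denominators of a germ $f$ at infinity satisfy non-hermitian orthogonality relations on a contour that may be deformed. Stahl's theory selects this contour by minimizing the capacity among all compact sets outside which $f$ is single-valued. The original proof that a minimizer exists was recently found to be incorrect. It has been replaced when the singularities of $f$ form a polar set, and the general statement has remained a conjecture. We prove this conjecture for every germ, together with uniqueness and a sharp stability inequality. We also solve the corresponding problems for several germs and for external fields created by point charges of both signs. Wherever the relevant branches can be continued, the optimal contour consists of trajectories of a quadratic differential.

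The unknown in our approach is a Green function that is continued through the contour with a change of sign. We construct it by a variational argument on the Riemann surface of $f$, and recover the contour from it at the end.
\end{abstract}

\section{Introduction}

Let $f(z)=\sum_{k\ge0}c_kz^{-k}$ converge in a neighborhood of infinity. The denominator $Q_n$ of its $n$th diagonal Pad\'e approximant satisfies
\begin{equation}\label{orth}
\oint_{\mathcal C} z^k\,Q_n(z)\,f(z)\,dz=0,\qquad k=0,\dots,n-1,
\end{equation}
where $\mathcal C$ is a large circle. If $f$ is the Cauchy transform of a positive measure on an interval, the circle collapses onto that interval and \eqref{orth} becomes ordinary orthogonality. In general no position of $\mathcal C$ is distinguished in advance, and the first step of any asymptotic analysis is to find one.

Denote by $\mathcal K(f)$ the family of compact sets $K\subset\C$ with connected complement such that $f$ has a single-valued meromorphic continuation to $\CC\setminus K$. The right position of the contour is expected to be given by the problem
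\begin{equation}\label{mincap}
\cp K\longrightarrow\min,\qquad K\in\mathcal K(f),
\end{equation}
where $\cp$ is the logarithmic capacity. This principle goes back to Nuttall, see \cite{NS}. It underlies Stahl's convergence theorem \cite{St86,St97} and the theory of Gonchar and Rakhmanov for varying weights \cite{GR}.

Stahl \cite{St85,St12} stated that \eqref{mincap} has a solution for every germ. However, Komlov \cite{Ko} recently showed that the proof in both papers contains an essential mistake. He gave a different proof for germs that can be continued along every path avoiding a fixed polar compact set, and he discusses the unrestricted statement as \emph{Stahl's conjecture}. To our knowledge, his is the most general existence theorem available. Existence results for weighted versions of \eqref{mincap} can be found in \cite{BSY,BS,KS,Ra}. They concern functions with finitely many branch points, or families of contours with boundedly many components.

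For a general germ, the sets in $\mathcal K(f)$ may have infinitely many components, and capacity is not continuous under Hausdorff convergence of such sets. Moreover, each branch of $f$ may have its own natural boundary, so that moving a cut slightly can take us out of $\mathcal K(f)$.

We avoid these difficulties by means of a signed Green function. A similar function appears in the study of Jacobi polynomials with varying non-classical parameters by Mart\'{\i}nez-Finkelshtein and Orive \cite{MFO}. There the contour of orthogonality is read off from an explicit function $H$. It is placed where $|H|\le1$, and on the part that attracts the zeros one has $|H_+H_-|=1$. Thus $\log|H|$ continues harmonically through that part after a change of sign. For an arbitrary germ there is no formula for $H$, but the function obtained by changing the sign still makes sense on the Riemann surface of $f$. We take it as the unknown, and show that the optimal contour is characterized by its \emph{superharmonicity}.

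The purpose of this paper is to prove Stahl's conjecture in this way, and to construct the analogue of $\log |H|$ for arbitrary germs and arbitrary finite systems of point charges. We do not address the convergence of Pad\'e approximants, and the Riemann--Hilbert part of \cite{MFO} is not needed.

One source should be acknowledged. The pair of differential inequalities in Proposition \ref{prop:ineq} is modelled on the work of Conti, Terracini and Verzini \cite{CTV} on finitely many segregated densities. That work is close to the theory of harmonic maps into trees \cite{GS}, which Wolf \cite{Wo} used to construct quadratic differentials. In our situation the densities are the sheets of a surface. There may be infinitely many of them, they cannot be numbered globally, and they may end at natural boundaries.

Section 2 contains the definitions and the main results, along with two lemmas that are proved in Section 3. The relaxed extremal problem is solved in Section 4, and the theorems are deduced from it in Section 5.

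\section{Main results}

\subsection{Basic definitions}

Let $X$ be a Riemann surface, not necessarily connected, with a locally biholomorphic map $\pi:X\to\CC$. We mark points $p_1,\dots,p_m\in X$, at least one in each component, with distinct projections $z_i=\pi(p_i)$, and give them weights $a_i>0$. Put $Z=\{z_1,\dots,z_m\}$. In the main example the $p_i$ are meromorphic germs, and $X$ is the space of all germs obtained from them by meromorphic continuation.

A component of $X$ is \emph{exceptional} if $\pi$ maps it injectively onto the complement of a polar set. We assume that
\begin{equation}\label{H}\tag{H}
\text{each exceptional component carries less than half of the total weight.}
\end{equation}
For one germ, this only excludes the case in which $f$ is single-valued outside a polar set.

Let $\zeta_i=(z-z_i)/\varrho$, or $\zeta_i=1/(\varrho z)$ if $z_i=\infty$. We fix $\varrho$ so small that the discs $\{|\zeta_i|<2\}$ are disjoint and lift homeomorphically to neighborhoods of the points $p_i$. These neighborhoods are the \emph{marked discs}. By $M_{i,r}(v)$ we denote the mean of $v$ over the circle $|\zeta_i|=r$ in the $i$th marked disc.

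We shall use the Sobolev space $H^1_0(X)$, the completion of $C_c^\infty(X)$ in the norm
$$
\Big(\int_X|\nabla v|^2+\int_Xv^2\,dA\Big)^{1/2}.
$$
Here $dA$ is the spherical area, normalized to have mass one on $\CC$ and pulled back to $X$. The square root of the Dirichlet integral is denoted by $\|\nabla v\|$. Let
$$
\VV=\big\{u\in H_0^1(X):\ u\ge0,\ \text{and for a.e.\ $z$, $u>0$ at no more than one point of }\pi^{-1}(z)\big\}.
$$
With $u\in\VV$ we associate its \emph{projection} $U$ and its \emph{signed version} $\widehat u$:
\begin{equation}\label{hat}
U(z)=\sum_{\pi(p)=z}u(p),\qquad \widehat u=2u-U\circ\pi .
\end{equation}
Hence $\widehat u^{\,+}=u$ and $|\widehat u|=U\circ\pi$ a.e.

\begin{lemma}\label{lem:proj}
If $u\in\VV$, then $U\in H^1(\CC)$, $\|\nabla U\|=\|\nabla u\|$ and $\int U^2dA=\int u^2dA$. The class $\VV$ is sequentially closed under weak convergence in $H_0^1(X)$.
\end{lemma}

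\begin{lemma}\label{lem:coer}
Under \eqref{H} there are constants $c_0,C_0>0$ such that
\begin{equation}\label{coer}
\sum_i a_iM_{i,1}(\widehat u)\le C_0\|\nabla u\|-c_0\int U\,dA,\qquad u\in\VV .
\end{equation}
\end{lemma}

An open set $D\subset\CC$ is \emph{admissible} if it contains $Z$, each of its components meets $Z$, and there is a continuous map $s:D\to X$ with $\pi\circ s=\mathrm{id}$ and $s(z_i)=p_i$. Such a map is unique. We write $\widetilde D=s(D)$ and $K=\CC\setminus D$. The set $K$ is not polar: otherwise the indicator function of $\widetilde D$ would belong to $\VV$, have zero gradient, and violate \eqref{coer}.

Thus we may define
$$
G_D=\sum_i a_i\,g_D(\cdot,z_i),
$$
where $g_D(\cdot,z_i)$ is the Green function of the component containing $z_i$, extended by zero. Near $z_i$ we have $G_D=a_i\log(1/|\zeta_i|)+\gamma_i+o(1)$, and we set
\begin{equation}\label{E}
E(D)=\sum_ia_i\gamma_i .
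\end{equation}
We call $D$ \emph{extremal} if it maximizes $E$ among admissible sets. For $m=1$, $z_1=\infty$ and $a_1=1$ we have $E(D)=-\log(\varrho\,\cp K)$, which gives problem \eqref{mincap}.

Finally, the \emph{signed Green function} of $D$ is
\begin{equation}\label{signed}
\widehat G_D=\begin{cases}\phantom{-}G_D\circ\pi&\text{on }\widetilde D,\\ -G_D\circ\pi&\text{on }X\setminus\widetilde D.\end{cases}
\end{equation}
We say that $D$ is \emph{balanced} if $\Delta\widehat G_D\le0$ on $X\setminus\pi^{-1}(Z)$ in the sense of distributions.

\subsection{Existence and uniqueness}

We begin with Stahl's conjecture.

\begin{theorem}\label{th:stahl}
For every germ $f$ meromorphic at infinity there is a set $K_f\in\mathcal K(f)$ of minimal capacity with the following property: if $K\in\mathcal K(f)$ has the same capacity, then $K_f\subset K$ and $K\setminus K_f$ is polar.
\end{theorem}

It is a consequence of the following result for several points.

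\begin{theorem}\label{th:main}
Assume \eqref{H}.
\begin{enumerate}
\item[\rm(a)] There is an extremal set $D_*$ for which $\widehat G_{D_*}^{\,+}$ is continuous on $X\setminus\{p_1,\dots,p_m\}$.
\item[\rm(b)] Suppose that the weights cannot be split into two groups with equal sums. Then every extremal set $D$ is contained in $D_*$, and $D_*\setminus D$ is polar.
\end{enumerate}
\end{theorem}

Extremal sets can be recognized by a local condition, and the deficit in $E$ controls the distance to them.

\begin{theorem}\label{th:crit}
Assume \eqref{H}. An admissible set is extremal if and only if it is balanced. Let $D'$ be balanced, and let $D$ be admissible, with lift $s$ and complement $K$. Define
$$
d=\big|G_D-\widehat G_{D'}\circ s\big|\quad\text{in }D,\qquad d=G_{D'}\quad\text{on }K.
$$
Then $d\in H^1(\CC)$ and
\begin{equation}\label{stab}
\|\nabla d\|^2\le2\pi\big(E(D')-E(D)\big).
\end{equation}
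\end{theorem}

\begin{remark}
For one germ at infinity with weight one, the right side of \eqref{stab} is $2\pi\log(\cp K/\cp K_f)$. Equality holds for $f(z)=(z^2-1)^{-1/2}$ when $K$ is a filled ellipse with foci $\pm1$, so the constant is sharp.

Suppose that an analytic arc of $K$ separates two different branches, and that one of them continues across the arc. The balance condition then says that the normal derivative of $G_D$ from the side of this branch does not exceed the one from the other side. If both branches continue, we get the usual symmetry, or $S$-property.
\end{remark}

\begin{remark}
Neither hypothesis on the weights in Theorem \ref{th:main} can be dropped. Let $z_1=0$, $z_2=\infty$ and $D_r=\CC\setminus\{|z|=r\}$, so that $E(D_r)=(a_1^2-a_2^2)\log r+\mathrm{const}$. If $X$ consists of two spheres and $a_1\ne a_2$, the supremum of $E$ is infinite. If $X$ is the disjoint union of the discs $|z|<2$ and $|z|>1/2$, and $a_1=a_2$, then all $D_r$ with $1/2<r<2$ are balanced. In this case a closed contour slides along level curves, much as the curves $\Gamma_r$ do in \cite{MFO}.
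\end{remark}

\subsection{Trajectories and external fields}

The set $K_*=\CC\setminus D_*$ may contain natural boundaries, about which nothing can be said in general. Away from them it has the classical structure.

\begin{theorem}\label{th:traj}
Let $D_*$ be as in Theorem {\rm\ref{th:main}(a)}, and let $B\subset\C\setminus Z$ be a disc that meets $D_*$. Assume that $\pi$ maps homeomorphically onto $B$ each component of $\pi^{-1}(B)$ that meets $\widetilde D_*$. Then $q=(2\,\partial G_{D_*}/\partial z)^2$ extends from $D_*\cap B$ to a holomorphic function $q\not\equiv0$ in $B$. In a neighborhood of each $x\in K_*\cap B$,
\begin{equation}\label{traj}
G_{D_*}(z)=\Big|\Re\int_x^z\sqrt{q(t)}\,dt\Big| .
\end{equation}
In particular, $K_*\cap B$ is a locally finite union of trajectories of $-q(z)\,dz^2$ and their endpoints, and it has the $S$-property.
\end{theorem}

Next we turn to varying weights. Let $X_+$ be a marked surface as above, with $z_1=\infty$. Take distinct points $y_1,\dots,y_l\in\C\setminus Z$, $l\ge1$, and numbers $b_j>0$ with $\sum a_i-\sum b_j=1$. They define the external field
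$$
\Phi(z)=\sum_{i\ge2}a_i\log|z-z_i|-\sum_jb_j\log|z-y_j| .
$$
Write $V^\nu(z)=-\int\log|z-t|\,d\nu(t)$. For $D$ admissible for $X_+$, let
$$
I(D)=\inf_\nu\Big(\int V^\nu d\nu+2\int\Phi\,d\nu\Big),
$$
where $\nu$ runs over the probability measures on $\CC\setminus D$. Maximizing $I$ is the max--min energy problem of \cite{GR,Ra}.

\begin{theorem}\label{th:field}
Assume that each exceptional component of $X_+$ carries weight less than $(\sum a_i+\sum b_j)/2$. Let $X$ be the disjoint union of $X_+$ and a sphere marked at the points $y_j$ with weights $b_j$. Write the set $D_*$ for $X$ as $D_+\cup D_-$, where $D_+$ lifts to $X_+$ and $D_-$ to the sphere. Then $D_+$ maximizes $I$. Its equilibrium measure $\nu$ is supported on $K_*$, and for some constant $c$,
\begin{equation}\label{logH}
c-V^\nu-\Phi=\begin{cases}\phantom{-}G_{D_*}&\text{in }D_+,\\ -G_{D_*}&\text{in }D_-.\end{cases}
\end{equation}
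\end{theorem}

\begin{remark}
The function \eqref{logH} is the general form of $\log|H|$. To see this, consider the case $-1<A<0<B$ of \cite{MFO}, in the notation of that paper. Let $X_+$ consist of the surface of $\log\frac{z-1}{z+1}$, marked over $\infty$ with weight $(A+B+2)/2$, and of a sphere marked at $1$ with weight $-A/2$. Take $y_1=-1$ and $b_1=B/2$. By \cite[Lemma 1]{MFO}, the set $\mathcal N=\{|H|=1\}$ is formed by two loops joined by a segment. Its complement is admissible, with Green function $\big|\log|H|\big|$. No arc of $\mathcal N$ has the same sheet on both sides, so the complement is balanced, and hence extremal.
\end{remark}

\section{Proof of the auxiliary lemmas}

We use the following standard facts, see \cite{HKM}. As usual, q.e.\ means outside a polar set.
\begin{enumerate}
\item[(F1)] The operations $\max$ and $\min$ are continuous in $H^1$, and the gradient of a function vanishes a.e.\ on each of its level sets. If $0\le v\le w$, $v\in H^1(X)$ and $w\in H_0^1(X)$, then $v\in H^1_0(X)$.
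\item[(F2)] A function in $H^1(\CC)$ belongs to $H_0^1(\Omega)$ if and only if its quasicontinuous representative vanishes q.e.\ outside $\Omega$.
\item[(F3)] Let $\CC\setminus\Omega$ be non-polar, and let $\sigma$ be a measure of finite energy with compact support in $\Omega$. Then the Green potential of $\sigma$ is the only solution of $-\Delta v=2\pi\sigma$ in $H^1_0(\Omega)$.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:proj}]
Take Lipschitz functions $v_n\ge0$ with compact support that tend to $u$ in $H_0^1(X)$. Let $V_n(z)$ be the maximum of $v_n$ over $\pi^{-1}(z)$, or zero if this fibre is empty. By compactness of the support, $V_n$ is locally the maximum of finitely many Lipschitz functions. For a.e.\ $z$, the value $U(z)$ is the maximum of $u$ over the fibre. Therefore, a.e.,
$$
|\nabla V_n|^2\le\sum_{\pi(p)=z}|\nabla v_n(p)|^2,\qquad |V_n-U|^2\le\sum_{\pi(p)=z}|v_n(p)-u(p)|^2 .
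$$
So $V_n$ is bounded in $H^1(\CC)$ and tends to $U$ in $L^2$, whence $U\in H^1(\CC)$. Up to null sets, $\pi$ maps $\{u>0\}$ bijectively onto $\{U>0\}$, and $u=U\circ\pi$ on the former set. The two identities now follow from (F1).

If $u_n\in\VV$ converge weakly, a subsequence converges a.e.\ by Rellich's theorem. For two different lifts $s_1,s_2$ of a disc, the relation $(u_n\circ s_1)(u_n\circ s_2)=0$ passes to the limit. Countably many such pairs account for all pairs of points in a common fibre, so the limit belongs to $\VV$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:coer}]
Otherwise there are $u_n\in\VV$, which we normalize by $\int U_n\,dA=1$, such that
\begin{equation}\label{contra}
\sum_ia_iM_{i,1}(\widehat u_n)>n\|\nabla u_n\|-1/n .
\end{equation}
Since $|\widehat u_n|=U_n\circ\pi$, the trace and Poincar\'e inequalities bound the left side by $C(1+\|\nabla u_n\|)$. Hence $\|\nabla u_n\|\to0$, and $U_n\to1$ in $H^1(\CC)$.

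By Lemma \ref{lem:proj}, a subsequence of $u_n$ converges weakly to some $u\in\VV$ with $\nabla u=0$. From $u_n(u_n-U_n\circ\pi)=0$ we see that $u$ equals $0$ or $1$ on each component of $X$. If $u=1$ on a component $Y$, then $\pi$ is injective on $Y$, because $u\in\VV$. Moreover $1\in H_0^1(\pi(Y))$, so $Y$ is exceptional by (F2). There is at most one such component, since its projection has full measure. Thus the left side of \eqref{contra} tends to $\sum_i a_i(2u(p_i)-1)$, which is negative by \eqref{H}. This contradicts \eqref{contra}.
\end{proof}

\section{Variational analysis}

\subsection{The relaxed problem $D\mapsto u$}

In order to work with finite energies we spread the poles over small circles. For $0<\delta<1/2$ put
$$
L=\log(1/\delta),\qquad \lambda^2=2\pi L\sum_i a_i^2,\qquad \sigma=\sum_i a_i\sigma_i,
$$
where $\sigma_i$ is the uniform probability measure on $|\zeta_i|=\delta$. We consider the functional
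\begin{equation}\label{J}
J_\delta(u)=\|\nabla u\|^2-4\pi\sum_ia_iM_{i,\delta}(\widehat u),\qquad u\in\VV .
\end{equation}
Note that the second term involves $\widehat u$ rather than $u$. It penalizes the use of a wrong sheet over the poles.

Let $D$ be admissible and contain the closed discs $|\zeta_i|\le\delta$. Put $\chi=\sum_i a_i\log^+(\delta/|\zeta_i|)$, each term being supported in its own disc. Then $U_D=G_D-\chi$ is the Green potential of $\sigma$ in $D$. By (F3), the function $u_D$ equal to $U_D\circ\pi$ on $\widetilde D$ and to zero elsewhere belongs to $\VV$. By (F3) and the mean value property,
\begin{equation}\label{JE}
\|\nabla U_D\|^2=2\pi\int U_D\,d\sigma=2\pi E(D)+\lambda^2,\qquad J_\delta(u_D)=-2\pi E(D)-\lambda^2 .
\end{equation}

\begin{proposition}\label{prop:min}
The functional $J_\delta$ attains its minimum on $\VV$. Every minimizer satisfies $\|U\|_{H^1(\CC)}\le C(1+\sqrt L)$, with $C$ independent of $\delta$.
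\end{proposition}

\begin{proof}
The union of the discs $|\zeta_i|<1$ is admissible and has $E=0$, so $\inf J_\delta\le-\lambda^2$. Let $e=\|\nabla u\|$, and let $e_i^2$ be the Dirichlet integral of $U$ over the annulus $\delta<|\zeta_i|<1$. Since $|\nabla\widehat u|=|\nabla U|\circ\pi$ a.e., the Cauchy--Schwarz inequality gives
$$
M_{i,\delta}(\widehat u)-M_{i,1}(\widehat u)\le\sqrt{L/2\pi}\;e_i .
$$
Using $\sum e_i^2\le e^2$ and \eqref{coer}, we obtain
$$
J_\delta(u)\ge(e-\lambda)^2-\lambda^2-4\pi C_0e+4\pi c_0\int U\,dA .
$$
If $J_\delta(u)\le-\lambda^2$, it follows that $e\le2\lambda+4\pi C_0$ and $\int U\,dA\le C_0e/c_0$. The Poincar\'e inequality yields the stated bound.

Consequently there is a minimizing sequence with $u_n\to u\in\VV$ weakly in $H_0^1(X)$ and $U_n\to U_\infty$ weakly in $H^1(\CC)$. From $U_n\circ\pi\ge u_n$ we get $U_\infty\ge U$. The inequality may be strict, since part of $u_n$ can escape to the ideal boundary of $X$. However,
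$$
J_\delta(u)=\|\nabla u\|^2-8\pi\sum_i a_iM_{i,\delta}(u)+4\pi\int U\,d\sigma ,
$$
and the traces converge. So $J_\delta(u)\le\liminf J_\delta(u_n)$.
\end{proof}

\subsection{The change of sign $u\mapsto\widehat u$}

Let $B\subset\CC$ be a disc with a homeomorphic lift $\widetilde B\subset X$. We identify $B$ and $\widetilde B$ by means of $\pi$. Observe that $\widetilde B$ is a whole component of $\pi^{-1}(B)$. Nothing is assumed about the other components.

\begin{proposition}\label{prop:ineq}
Let $u$ minimize $J_\delta$. Then, on $\widetilde B$,
\begin{equation}\label{ineq}
-\Delta u\le2\pi\sigma,\qquad-\Delta\widehat u\ge-2\pi\sigma .
\end{equation}
If $\widetilde B$ is a marked disc, then $-\Delta\widehat u\ge2\pi\sigma$ on $\widetilde B$.
\end{proposition}

\begin{proof}
Let $0\le\varphi\in C_c^\infty(B)$ and $t>0$. First replace $u$ by $(u-t\varphi)^+$ on $\widetilde B$, leaving it unchanged elsewhere. The new function is in $\VV$ by (F1). Its Dirichlet integral is at most
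$$
\|\nabla u\|^2-2t\int_{\widetilde B}\nabla u\cdot\nabla\varphi+O(t^2),
$$
and its signed version differs from $\widehat u$ by at most $t\varphi\circ\pi$. Minimality gives $\int_{\widetilde B}\nabla u\cdot\nabla\varphi\le2\pi\int\varphi\,d\sigma$, which is the first inequality.

For the second one we enlarge the sheet $\widetilde B$ at the expense of all the others:
\begin{equation}\label{var}
u_t=\begin{cases}(\widehat u+t\varphi)^+&\text{on }\widetilde B,\\ (u-t\varphi\circ\pi)^+&\text{on }X\setminus\widetilde B.\end{cases}
\end{equation}
This function coincides with $u$ outside $\pi^{-1}(\supp\varphi)$, and so it is locally in $H^1$. Its norm is finite, because outside $\widetilde B$ it vanishes where $u$ does, and $\pi$ is essentially injective on $\{u>0\}$. Since $0\le u_t\le u+t\varphi\,1_{\widetilde B}$, (F1) shows that $u_t\in H_0^1(X)$.

Take a typical $z\in B$, and let $p\in\widetilde B$ lie over it. There are two cases.
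\begin{itemize}
\item If $u$ vanishes on the rest of the fibre, so does $u_t$, and $u_t(p)=u(p)+t\varphi(z)$.
\item If $u(p')>0$ at another point $p'$ of the fibre, then $\widehat u(p)=-u(p')$. Hence $u_t(p)$ and $u_t(p')$ are the positive and negative parts of $t\varphi(z)-u(p')$, and $u_t$ vanishes on the rest of the fibre.
\end{itemize}
In both cases at most one value is positive, so $u_t\in\VV$. We also see that
$$
\widehat u_t=\widehat u+t\varphi\ \text{ on }\widetilde B,\qquad U_t=|\widehat u+t\varphi|\ \text{ on }B,\qquad|\widehat u_t-\widehat u|\le t\varphi\circ\pi\ \text{ on }X .
$$
By Lemma \ref{lem:proj},
$$
\|\nabla u_t\|^2=\|\nabla u\|^2+2t\int_{\widetilde B}\nabla\widehat u\cdot\nabla\varphi+O(t^2).
$$
The sum $\sum a_iM_{i,\delta}(\widehat u)$ changes by at least $-t\int\varphi\,d\sigma$, and by exactly $t\int\varphi\,d\sigma$ if $\widetilde B$ is a marked disc. Letting $t\to0$ in $J_\delta(u_t)\ge J_\delta(u)$ proves the remaining assertions.
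\end{proof}

\subsection{Continuity}

A priori the set $\{u>0\}$ is only defined up to a null set. To continue $f$ into it, we need it to be open.

\begin{proposition}\label{prop:cont}
Every minimizer $u$ of $J_\delta$ has a representative that is continuous on $X$.
\end{proposition}

\begin{proof}
The measure $\sigma$ has a continuous potential, so on $\widetilde B$ there is a continuous $N$ with $-\Delta N=2\pi\sigma$. By \eqref{ineq}, $u-N$ agrees a.e.\ with a subharmonic function, and $\widehat u+N$ with a superharmonic one. Define $u$ and $\widehat u$ at every point as the limits of their averages over small discs. Then $u$ is upper semicontinuous and $\widehat u$ is lower semicontinuous. Both are finite, because $0\le u<\infty$ and $-\infty<\widehat u\le u$.

If a function is semicontinuous at a point and its averages tend to its finite value there, then that point is a Lebesgue point. So every point is a Lebesgue point of both $u$ and $\widehat u$. The identity $u=\widehat u^{\,+}$, known a.e., therefore holds everywhere. Its right side is lower semicontinuous, so $u$ is continuous.
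\end{proof}

\subsection{Recovering the domain $u\mapsto D$}

\begin{proposition}\label{prop:dom}
For all sufficiently small $\delta$, every minimizer $u$ of $J_\delta$ has the form $u_D$, where $D$ is admissible, balanced, and contains the discs $|\zeta_i|\le\delta$. Moreover, $\widetilde D=\{u>0\}$ for the continuous representative of $u$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:ineq}, the function
$$
v=\widehat u+a_i\log\max(|\zeta_i|,\delta)
$$
is superharmonic in the $i$th marked disc. It satisfies $v\ge-U-a_i\log^+(1/|\zeta_i|)$ a.e. We apply the mean value inequality on discs of radius one and use Proposition \ref{prop:min}. This gives
$$
\widehat u\ge a_iL-C(1+\sqrt L)\qquad\text{for }|\zeta_i|\le\delta ,
$$
with $C$ independent of $\delta$. For small $\delta$, then, $u>0$ on these closed discs.

The set $\widetilde D=\{u>0\}$ is open. The map $\pi$ is injective on it, since two of its points with the same projection would have neighborhoods contradicting $u\in\VV$. Put $D=\pi(\widetilde D)$. On $\widetilde D$ we have $\widehat u=u$, and the only points of $\widetilde D$ over $\supp\sigma$ lie in the marked discs. Thus Proposition \ref{prop:ineq} gives $-\Delta U=2\pi\sigma$ in $D$.

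If $v_n\in C_c^\infty(X)$ tend to $u$, then the functions $\min\big(v_n^+,(u-1/n)^+\big)$ also tend to $u$, by (F1). By continuity of $u$ they have compact support in $\widetilde D$. Hence $U\in H_0^1(D)$.

On a component of $\widetilde D$ without marked points, $u$ would be a harmonic function of class $H_0^1$, and so a positive constant. By continuity that component would be a component of $X$, which is impossible. Therefore $D$ is admissible, and $u=u_D$ by (F3).

Over the complement of the closed discs $|\zeta_i|\le\delta$ we have $\widehat G_D=\widehat u$, which is superharmonic by \eqref{ineq}. Over $D\setminus Z$ the function $\widehat G_D$ is locally $\pm G_D\circ\pi$, which is harmonic. These two open sets cover $X\setminus\pi^{-1}(Z)$, so $D$ is balanced.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorems \ref{th:main} and \ref{th:crit}}

We start with \eqref{stab}. Let $D'$ be balanced and $D$ admissible. Choose $\delta$ so that both sets contain the discs $|\zeta_i|\le\delta$, and abbreviate $u=u_D$, $u'=u_{D'}$. Put $h=\widehat{u'}\circ s$ in $D$. Then $h\in H^1(D)$ and $|\nabla h|=|\nabla U'|$ a.e.\ in $D$.

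Near the closed discs $h=U'$, and elsewhere $h=\widehat G_{D'}\circ s$. Hence $-\Delta h\ge2\pi\sigma$ in $D$. Testing this inequality with the nonnegative function $U\in H_0^1(D)$, we get
$$
\int_D\nabla h\cdot\nabla U\ge2\pi\int U\,d\sigma=\|\nabla U\|^2 .
$$
Together with \eqref{JE}, this yields
\begin{equation}\label{comp}
\begin{split}
\int_D|\nabla(U-h)|^2+\int_K|\nabla U'|^2&=\|\nabla U\|^2+\|\nabla U'\|^2-2\int_D\nabla h\cdot\nabla U\\
&\le\|\nabla U'\|^2-\|\nabla U\|^2=2\pi\big(E(D')-E(D)\big).
\end{split}
\end{equation}
Observe that $U-h=G_D-\widehat G_{D'}\circ s$. Let $T$ be the projection of $\min(u,u')\in\VV$. Considering separately the points where $u$ and $u'$ use the same sheet and those where they do not, we find $d=U+U'-2T$ a.e. So $d\in H^1(\CC)$ by Lemma \ref{lem:proj}, and the left side of \eqref{comp} is $\|\nabla d\|^2$. This proves \eqref{stab}. In particular, every balanced set is extremal.

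Propositions \ref{prop:min}--\ref{prop:dom} provide a balanced set $D_*$ with the continuity property in Theorem \ref{th:main}(a), so that assertion is proved. Together with \eqref{JE} they also show that, for all sufficiently small $\delta$,
\begin{equation}\label{minJ}
\min_\VV J_\delta=-2\pi E(D_*)-\lambda^2 .
\end{equation}
If $D$ is any extremal set, then by \eqref{JE} and \eqref{minJ} the function $u_D$ minimizes $J_\delta$ for small $\delta$. By Proposition \ref{prop:dom}, $\widehat G_D$ agrees a.e.\ with the signed Green function of a balanced set. Thus $D$ is balanced, and Theorem \ref{th:crit} is proved.

For Theorem \ref{th:main}(b), let $D$ be extremal and take $D'=D_*$ above. By \eqref{stab}, $d$ is a constant. The function $\psi=U-h$ is harmonic near $Z$ and has modulus $d$, so $\psi(z_i)=\pm d$. On the other hand, by \eqref{E},
$$
\sum_ia_i\psi(z_i)=E(D)-E(D_*)=0 .
$$
The assumption on the weights forces $d=0$. Hence $u'=u$ a.e.\ on $\widetilde D$. Both functions are continuous there, so $u'>0$ on $\widetilde D$, that is, $D\subset D_*$. Finally, $d=0$ gives $U=U'$ a.e., and hence q.e. Since $U=0$ q.e.\ on $K$ and $U'>0$ in $D_*$, the set $D_*\cap K$ is polar. \qed

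\subsection{Proof of Theorem \ref{th:stahl}}

Let $X$ be the space of germs obtained from $f$ by meromorphic continuation, marked at $f$ with weight one. A continuation of $f$ to a domain $D\ni\infty$ is the same thing as a lift $s:D\to X$ with $s(\infty)=f$. So the admissible sets are exactly the complements of the sets in $\mathcal K(f)$.

If $X$ is exceptional, the polar set $K_f=\CC\setminus\pi(X)$ belongs to $\mathcal K(f)$ and is contained in all its members, and we are done. Otherwise \eqref{H} holds, and $E(D)=-\log(\varrho\,\cp K)$. A single weight cannot be split into two groups with equal sums, so both parts of Theorem \ref{th:main} apply, and we take $K_f=\CC\setminus D_*$. \qed

\subsection{Proof of Theorem \ref{th:traj}}

Shrinking $B$ slightly and taking $\delta$ small, we may assume that $B$ is disjoint from the discs $|\zeta_i|\le\delta$ and that $u=u_{D_*}$ minimizes $J_\delta$. Then $U=G_{D_*}$ in $B$.

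Let $F_t$ be the flow of a smooth vector field with compact support in $B$. Lift it to the components of $\pi^{-1}(B)$ that meet $\widetilde D_*$, and extend it by the identity to a diffeomorphism $\widetilde F_t$ of $X$. Then $u\circ\widetilde F_t\in\VV$, its projection is $U\circ F_t$, and the second term in \eqref{J} does not change. Hence $\|\nabla(U\circ F_t)\|^2$ is minimal at $t=0$. Differentiating in $t$, we obtain the usual equation for inner variations,
$$
\frac{\partial}{\partial\bar z}\Big(\frac{\partial U}{\partial z}\Big)^2=0\quad\text{in }B,
$$
in the sense of distributions. By Weyl's lemma, $q=(2\,\partial U/\partial z)^2$ is holomorphic in $B$. It is not identically zero, because $U$ is not constant in any open subset of $D_*$. In particular, $U$ has a locally Lipschitz representative in $B$. This representative is subharmonic, as is any Green function extended by zero, away from its poles.

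We check that it vanishes on $K_*\cap B$. Suppose that $U>0$ on a closed disc $B'\subset B$. For each component $Y$ of $\pi^{-1}(B)$ that meets $\widetilde D_*$, consider the set $B'\cap\pi(Y\cap\widetilde D_*)$. It is open in $B'$. It is also closed, since $u$ is continuous on $Y$ and is at least $\min_{B'}U$ over this set. One of these sets is nonempty, and therefore $B'\subset D_*$.

Now let $x\in K_*\cap B$, and let $k\ge0$ be the order of vanishing of $q$ at $x$. A suitable small neighborhood of $x$ is divided into $k+2$ sectors. On each of them a branch of $\xi+i\eta=\int_x^z\sqrt q\,dt$ is a conformal map onto a half-disc in $\xi>0$. In this coordinate $U_\eta=0$ and $U_\xi=\pm1$ a.e. So $U$ depends only on $\xi$, and by subharmonicity it is a convex function of $\xi$. It is nonnegative and tends to zero as $\xi\to0$. Hence $U=\xi$, which is \eqref{traj}. \qed

\subsection{Proof of Theorem \ref{th:field}}

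The additional sphere carries less than half of the total weight, because $\sum a_i>\sum b_j$. So $X$ satisfies \eqref{H}. In this proof the $y_j$ are counted among the marked points in $Z$, $\sigma$ and $\lambda$. We write $\sigma=\sigma_++\sigma_-$, where $\sigma_-$ is the part surrounding the $y_j$.

Let $h_*$ be the restriction of $-\widehat G_{D_*}$ to the additional sphere. It equals $\pm G_{D_*}$ in $D_\pm$. Since $D_*$ is balanced, $h_*$ has a representative that is subharmonic off $Z$. Its Riesz measure $\nu$ is supported on $K_*$, and has finite energy because $h_*$ is of class $H^1$ near $K_*$.

The function $h_*+V^\nu+\Phi$ is harmonic in $\C$ and grows at most logarithmically, so it is a constant $c$. Comparing the coefficients of $\log|z|$ at infinity shows that $\nu$ has mass one. By (F2), $h_*=0$ q.e.\ on $K_*$, and $h_*<0$ in $D_-$. These are the conditions that characterize the equilibrium measure of $\CC\setminus D_+$ in the field $\Phi$, see \cite[Theorems I.1.3 and I.3.3]{ST}. This proves \eqref{logH}.

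Now let $D$ be any admissible set for $X_+$. Its complement is not polar, since otherwise the indicator function of $\widetilde D$ would violate \eqref{coer} for $X$. Let $\mu$ be the equilibrium measure of $\CC\setminus D$ and $c'$ its equilibrium constant, and put $h=c'-V^\mu-\Phi$. Then $h\le0$ q.e.\ outside $D$, $h=0$ $\mu$-a.e., and $\supp\mu$ does not meet $Z$. Also $I(D)=c'+\int\Phi\,d\mu$.

For small $\delta$, define $h_\delta$ by subtracting $a_i\log^+(\delta/|\zeta|)$ from $h$ at each $z_i$ and adding $b_j\log^+(\delta/|\zeta|)$ at each $y_j$, where $\zeta$ is the corresponding local coordinate. Then $h_\delta$ is positive on the closed discs $|\zeta|\le\delta$ around the $z_i$ and negative on those around the $y_j$. Moreover,
$$
h_\delta\in H^1(\CC),\qquad-\Delta h_\delta=2\pi(\sigma_+-\sigma_--\mu).
$$
By (F2), $h_\delta^+\in H^1_0(D)$. Placing $h_\delta^+$ on $\widetilde D$ and $h_\delta^-$ on the additional sphere, we obtain a function $u\in\VV$. Since $h_\delta=0$ $\mu$-a.e.,
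$$
\|\nabla u\|^2=2\pi\int|h_\delta|\,d\sigma,\qquad J_\delta(u)=-2\pi\int|h_\delta|\,d\sigma .
$$
By the mean value property,
$$
\int|h_\delta|\,d\sigma=\frac{\lambda^2}{2\pi}+c'-\sum_{i\ge2}a_iV^\mu(z_i)+\sum_jb_jV^\mu(y_j)+\kappa=\frac{\lambda^2}{2\pi}+I(D)+\kappa ,
$$
where $\kappa$ depends only on the marked points, the weights and $\varrho$. Comparison with \eqref{minJ} gives $I(D)+\kappa\le E(D_*)$. For $D=D_+$ we have $h=h_*$ and $u=u_{D_*}$, so equality holds. Hence $D_+$ maximizes $I$. \qed

\end{document}
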